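\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\title{On equitable list colourings and the Hajnal--Szemer\'edi theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph $G$ on $n$ vertices is equitably $k$-choosable if, whenever each vertex is given a list of $k$ colours, $G$ has a proper colouring from these lists that uses no colour more than $\lceil n/k\rceil$ times. We prove, for all $n$ and $k$, that every graph of maximum degree less than $k$ is equitably $k$-choosable. This is the list version of the Hajnal--Szemer\'edi theorem conjectured by Kostochka, Pelsmajer and West in 2003. Our colouring is in fact strongly equitable: it has no more classes of size $\lceil n/k\rceil$ than an equitable $k$-colouring has. The proof is elementary and gives a polynomial-time algorithm.
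\end{abstract}

\section{Introduction}
A \emph{perfect $K_r$-packing} of a graph $G$ is a partition of $V(G)$ into cliques of order $r$. An \emph{equitable $k$-colouring} of $G$ is a proper colouring with $k$ colours whose class sizes are as equal as possible. For graphs on $rk$ vertices, taking complements exchanges the two notions. The central result about both is the following theorem, which was conjectured by Erd\H{o}s.

\begin{thm}[Hajnal and Szemer\'edi~\cite{hs}]\label{hs}
Every graph $G$ with $\Delta(G)\le k-1$ has an equitable $k$-colouring.
\end{thm}

Shorter proofs were found by Kierstead and Kostochka~\cite{short} and by DeBiasio~\c{}\cite{debiasio}, and a fast algorithm is given in~\cite{kkms}. Much subsequent work relaxes the hypothesis on the degrees. Kierstead and Kostochka~\cite{ore} proved an Ore-type version. Balogh, Kostochka and Treglown~\cite{bkt} obtained a version for graphs with few edges, and conjectured one for degree sequences. Their conjecture was proved asymptotically by Treglown~\cite{treglown}, and exactly for triangle packings by Li and Zhang~\cite{lz}. The Brooks-type conjecture of Chen, Lih and Wu~\cite{clw} was recently proved by Choi and Sieniawski~\cite{cs}. See~\cite{survey} for a survey.

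In this paper we keep the hypothesis of Theorem~\ref{hs} and strengthen its conclusion, by allowing each vertex to specify the classes that it may join.

\subsection{Equitable colourings from lists}
A \emph{$k$-assignment} $L$ for a graph $G$ gives each vertex $v$ a set $L(v)$ of $k$ colours. An \emph{$L$-colouring} is a proper colouring in which each vertex $v$ receives a colour from $L(v)$. A colour may appear in very few lists, so it is natural to bound the class sizes from above only. Thus $G$ is \emph{equitably $k$-choosable} if for every $k$-assignment $L$ it has an $L$-colouring whose classes all have size at most $\lceil |G|/k\rceil$.

\begin{conj}[Kostochka, Pelsmajer and West~\cite{kpw}]\label{kpw}
Every graph $G$ with $\Delta(G)\le k-1$ is equitably $k$-choosable.
\end{conj}

Pelsmajer~\cite{pels} and Wang and Lih~\cite{wl} proved the conjecture for graphs of maximum degree at most $3$. The closest earlier result is the following.

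\begin{thm}[Kierstead and Kostochka~\cite{list}]
Let $G$ be a graph with $\Delta(G)\le D$. If $D\le 7$ then $G$ is equitably $(D+1)$-choosable. If $|G|\ge D^3$ then $G$ is equitably $(D+2)$-choosable.
\end{thm}

The same paper shows that lists of size about $7D/6$ always suffice.

Kierstead, Kostochka and Xiang~\cite{kkx} introduced a more demanding notion, which agrees with equitable colouring when all the lists are equal. Write
\[
|G|=(r-1)k+m,\qquad\text{where } 1\le m\le k,
\]
so that $r=\lceil |G|/k\rceil$. Given a $k$-assignment $L$, an $L$-colouring of $G$ is \emph{strongly equitable} if every class has size at most $r$ and at most $m$ classes have size exactly $r$. They proved that such colourings exist for planar graphs with $\Delta(G)\le k$ when $k\ge 9$. Our main result is Conjecture~\ref{kpw} in this stronger form.

\begin{thm}\label{main}
Let $k\in\mathbb N$, let $G$ be a graph with $\Delta(G)\le k-1$ and let $L$ be a $k$-assignment for $G$. Then $G$ has a strongly equitable $L$-colouring.
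\end{thm}

\begin{thm}\label{alg}
The colouring in Theorem~\ref{main} can be found in time polynomial in $|G|$ and $k$.
\end{thm}

\subsection{Packing cliques into prescribed sets}
In the language of packings, Theorem~\ref{main} has the following consequence.

\begin{cor}\label{pack}
Let $n,r\in\mathbb N$ with $r$ dividing $n$, and let $G$ be a graph on $n$ vertices with $\delta(G)\ge (1-1/r)n$. Suppose that $U_1,\dots,U_s\subseteq V(G)$ and that every vertex lies in $U_i$ for at least $n/r$ indices $i$. Then $V(G)$ can be partitioned into (possibly empty) cliques $Q_1,\dots,Q_s$ such that $Q_i\subseteq U_i$ and $|Q_i|\le r$ for all $i$.
\end{cor}

When $s=n/r$, every $U_i$ equals $V(G)$ and the cliques form a perfect $K_r$-packing.

\subsection{The method}
We use the recolouring framework of Kierstead and Kostochka~\cite{short}, which was adapted to lists in~\cite{list}. The digraph of possible moves, the accessible colours, the exchange of solo neighbours and the resulting clique property all come from that line of work. Our Case~1 is a weighted form of one of the two counts in~\cite{short}.

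The other count in~\cite{short} takes place inside a single colour class far along the digraph. With lists this can give no information, since the vertices that we wish to move need not have that colour in their lists. We count over all the accessible colours at once instead, and organise them by their dominator forest (a standard notion for flow graphs, see~\cite{lt}). The forest has two uses. It determines which exchanges keep all these colours accessible, and it tells us from which side to count the edges between two classes.

Section~\ref{secex} contains the extremal examples and the proof of Corollary~\ref{pack}. We prove Theorem~\ref{main} in Section~\ref{secproof} and Theorem~\ref{alg} in Section~\ref{secalg}. The proofs are self-contained; in particular, they do not use Theorem~\ref{hs}.

We write $d(v,X)$ for the number of neighbours of a vertex $v$ in a set $X$, and $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. Paths in digraphs are directed, do not repeat vertices, and may have length zero.

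\section{Extremal examples and the case $n\le k$}\label{secex}
The degree bound in Theorem~\ref{main} cannot be raised, since $K_{k+1}$ has maximum degree $k$ and is not $k$-colourable. The next observation shows that the bounds on the class sizes are also best possible, and that Theorem~\ref{main} contains Theorem~\ref{hs}.

\begin{prop}
Let $|G|=(r-1)k+m$ with $1\le m\le k$, and give every vertex the same list of $k$ colours. Then every $L$-colouring with classes of size at most $r$ has at least $m$ classes of size $r$. It has exactly $m$ such classes if and only if it is an equitable $k$-colouring.
\end{prop}
\begin{proof}
If $j$ classes have size $r$ then $|G|\le (r-1)k+j$, with equality precisely when the other $k-j$ classes have size $r-1$.
\end{proof}

If $n:=|G|\le k$ then Theorem~\ref{main} is immediate. Here $r=1$ and $m=n$, and we can greedily give all the vertices distinct colours.

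\begin{proof}[Proof of Corollary~\ref{pack}]
Put $k:=n/r$, so that $\Delta(\overline G)\le k-1$. Let $L(v)$ consist of $k$ indices $i$ with $v\in U_i$. Apply Theorem~\ref{main} to $\overline G$, and let $Q_i$ be the class of colour $i$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secproof}

\subsection{Preliminaries}
Fix $k$, and suppose that the theorem fails for a graph $G$ and a $k$-assignment $L$, with $n:=|G|$ as small as possible. Write $n=(r-1)k+m$ with $1\le m\le k$. By Section~\ref{secex}, $r\ge 2$. Let $\Gamma$ be the union of all the lists.

A \emph{near-colouring} is an $L$-colouring of $G-u$, for some vertex $u$, in which every class has size at most $r$ and at most $m-1$ classes have size $r$. A strongly equitable colouring of $G-u$ has these properties (also when $m=1$), so near-colourings exist by the minimality of $n$.

Given a near-colouring, let $V_\alpha$ denote the class of the colour $\alpha\in\Gamma$, which may be empty. Call $\alpha$ \emph{full} if $|V_\alpha|=r$, and \emph{light} otherwise. A vertex $v$, coloured or not, \emph{can move to} $\beta$ if $\beta\in L(v)$, $v\notin V_\beta$ and $v$ has no neighbour in $V_\beta$. Define a digraph on $\Gamma$ with an arc $\alpha\to\beta$ whenever some vertex of $V_\alpha$ can move to $\beta$. A colour is \emph{accessible} if it has a path to a light colour. In particular, light colours are accessible.

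To \emph{shift} along a path $\alpha_0\dots\alpha_j$, choose for each $i<j$ a vertex of $V_{\alpha_i}$ that can move to $\alpha_{i+1}$, and give it the colour $\alpha_{i+1}$. The result is an $L$-colouring, because each class receives at most one vertex. No vertex enters $V_{\alpha_0}$ and no vertex leaves $V_{\alpha_j}$. If $j\ge1$ then the first class shrinks by one, the last grows by one, and all other sizes are unchanged.

\begin{claim}\label{stuck}
In any near-colouring, the uncoloured vertex cannot move to an accessible colour.
\end{claim}
\begin{proof}
Suppose that it can move to an accessible colour $\alpha$. Shift along a path from $\alpha$ to a light colour, and then give the uncoloured vertex the colour $\alpha$. The only change in the class sizes is that one light class grows by one. So we have a strongly equitable $L$-colouring of $G$, a contradiction.
\end{proof}

Choose a near-colouring $f$ with as few full colours as possible and, subject to this, with as many accessible colours as possible. Let $u$ be its uncoloured vertex. From now on all notation refers to $f$ unless we say otherwise.

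\begin{claim}\label{almostfull}
If a full colour has a path to $\alpha$, then $|V_\alpha|\ge r-1$.
\end{claim}
\begin{proof}
Otherwise shifting along the path gives a near-colouring with fewer full colours.
\end{proof}

Let $\cA$ be the set of accessible colours. Let $\cB$ be the set of colours that can be reached by a path starting at a colour to which $u$ can move. By Claim~\ref{stuck}, $\cA\cap\cB=\emptyset$. Put $\cC:=\Gamma\setminus(\cA\cup\cB)$. All colours in $\cB\cup\cC$ are full. Define
\[
b:=|\cB|,\qquad c:=|\cC|,\qquad a:=k-b-c .
\]
Every list contains at least $a$ accessible colours, although $|\cA|$ may be much larger than $a$. Let $A$ and $C$ be the sets of vertices with colours in $\cA$ and $\cC$ respectively. Let $B$ consist of $u$ and the vertices with colours in $\cB$. Since $n\le rk$,
\begin{equation}\label{sizes}
|B|=rb+1,\qquad |C|=rc,\qquad |A|\le ra-1 .
\end{equation}

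By the definition of $\cB$, each $y\in B$ has a neighbour in $V_\alpha$ for every $\alpha\in L(y)\setminus\cB$. We measure its further neighbours in $A$ as follows. For $\alpha\in\cA$ put
\[
x_\alpha(y):=\begin{cases} d(y,V_\alpha)-1 & \text{if }\alpha\in L(y),\\ d(y,V_\alpha)&\text{otherwise.}\end{cases}
\]
So $x_\alpha(y)\ge 0$. Set $x(y):=\sum_{\alpha\in\cA}x_\alpha(y)$ and $X:=\sum_{y\in B}x(y)$. Since $k-1\ge d(y)\ge d(y,B)+(k-b)+x(y)$, we have
\begin{equation}\label{degB}
1\le d(y,B)+1\le b-x(y)\qquad\text{for all }y\in B .
\end{equation}
Each vertex of $C$ also has a neighbour in every accessible colour of its list. Hence
\begin{equation}\label{cross}
e(A,B)\ge a(rb+1)+X\qquad\text{and}\qquad e(A,C)\ge rac .
\end{equation}

\begin{claim}\label{release}
For every $y\in B$ there is a near-colouring $f_y$ that leaves $y$ uncoloured, agrees with $f$ outside $B$, and uses each colour as often as $f$ does.
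\end{claim}
\begin{proof}
Take $f_u:=f$. If $y\in V_\beta$, choose a path in $\cB$ that ends at $\beta$ and starts at a colour $\beta_0$ to which $u$ can move. Shift along this path, give $u$ the colour $\beta_0$, and uncolour $y$.
\end{proof}

\subsection{The forest of accessible colours}
For distinct $\alpha,\beta\in\cA$, say that $\alpha$ \emph{dominates} $\beta$ if every path from $\beta$ to a light colour contains $\alpha$ (possibly as its last colour). All colours on such a path are accessible. The following properties are standard, and we include their proof for completeness.

\begin{fact}\label{forest}
There is a rooted forest on $\cA$ in which the ancestors of each colour are exactly the colours that dominate it. Moreover:
\begin{itemize}
\item[(i)] If $\beta$ has parent $\alpha$, and $\beta\to\gamma$ with $\gamma\in\cA$, then $\gamma$ is $\alpha$ or a descendant of $\alpha$.
\item[(ii)] If two non-root colours are joined by arcs in both directions, then they are siblings or one is the parent of the other.
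\end{itemize}
\end{fact}
\begin{proof}
Fix a path from $\beta$ to a light colour. It contains every colour $\alpha$ that dominates $\beta$. Its final segment from $\alpha$ avoids $\beta$, so domination is antisymmetric, and it is then clearly transitive. Suppose that $\alpha'$ also dominates $\beta$ and comes after $\alpha$ on the path. Then $\alpha'$ dominates $\alpha$, for otherwise we could go from $\beta$ to $\alpha$ and on to a light colour while avoiding $\alpha'$. So the colours dominating $\beta$ form a chain, which gives the forest.

If (i) failed, a path from $\gamma$ to a light colour avoiding $\alpha$ would yield such a path from $\beta$. In (ii), suppose that neither colour is the parent of the other. By (i), the parent of each is an ancestor of the other, so the two parents coincide.
\end{proof}

Let $\cR$ be the set of roots, let $\cP:=\cA\setminus\cR$, and let $R$ and $P$ be the corresponding sets of vertices. A \emph{leaf} is a colour with no children; it may be a root. Let $\cN$ be the set of colours in $\cA$ that are not leaves. Put
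\[
p:=|\cP|,\qquad h:=a-p,\qquad t:=a-|\cN| .
\]
Light colours are roots, so all colours in $\cP$ are full. There are at most $k-1$ full colours, so $h=k-b-c-p\ge 1$. By~\eqref{sizes},
\begin{equation}\label{sizesR}
|P|=rp\qquad\text{and}\qquad |R|\le rh-1 .
\end{equation}
Write $\operatorname{ch}(\alpha)$ for the number of children of $\alpha$. These numbers sum to $p$, so
\begin{equation}\label{branch}
t=h+\sum_{\alpha\in\cN}(\operatorname{ch}(\alpha)-1).
\end{equation}
Each child of $\alpha$ is full and has a path to $\alpha$. So Claim~\ref{almostfull} gives
\begin{equation}\label{nonleaf}
|V_\alpha|\ge r-1\qquad\text{for all }\alpha\in\cN .
\end{equation}

Call a vertex of $A$ \emph{mobile} if it can move to an accessible colour. Every colour in $\cP$ is full and accessible, so its class contains a mobile vertex. An \emph{exit} of $\beta\in\cP$ is a vertex of $V_\beta$ that can move to the parent of $\beta$.

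Let $\alpha\in\cN$, and consider the subdigraph induced by the descendants of $\alpha$. A \emph{sink component} is a strong component that no arc of this subdigraph leaves. By Fact~\ref{forest}(i), a path from a sink component to a light colour stays in that component until it takes an arc to $\alpha$, and this arc starts at a child of $\alpha$. So every sink component contains a child of $\alpha$ that has an exit. From each sink component select one child of $\alpha$ with as many exits as possible, and call it a \emph{gate} of $\alpha$. Every gate has an exit, and the following hold.
\begin{itemize}
\item[(G1)] Every descendant of $\alpha$ has a path to a gate of $\alpha$ that uses only descendants of $\alpha$.
\item[(G2)] Suppose that a gate $\gamma$ has an arc to a sibling $\beta$. Then $\beta$ is not a gate, $\beta$ has no more exits than $\gamma$, and no other sibling of $\beta$ that is a gate has an arc to $\beta$.
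\end{itemize}
Indeed, in (G2) the colour $\beta$ lies in the sink component of $\gamma$.

\subsection{Exchanging solo neighbours}
Let $y\in B$ and $\alpha\in L(y)\cap\cA$. If $w$ is the only neighbour of $y$ in $V_\alpha$, we call $w$ a \emph{solo neighbour} of $y$. In this case let $f_{y,w}$ be obtained from $f_y$ by giving $y$ the colour $\alpha$ and uncolouring $w$. This is a near-colouring with the same class sizes as $f$. The classes of the colours in $\cA\setminus\{\alpha\}$ are the same as in $f$, and hence so are the arcs between these colours.

\begin{claim}\label{solo}
Let $w\in V_\alpha$ be a solo neighbour of $y\in B$. Then $w$ cannot move to a colour that has a path to a light colour avoiding $\alpha$. In particular, $w$ is not an exit.
\end{claim}
\begin{proof}
Such a colour would be accessible in $f_{y,w}$, and the uncoloured vertex $w$ could move to it, contrary to Claim~\ref{stuck}. The last assertion holds because $\alpha$ does not dominate its parent.
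\end{proof}

Say that a colour $\alpha\in L(y)\cap\cA$ is \emph{safe for $y$} if $d(y,V_\alpha)=1$ and every gate of $\alpha$ has an exit that is not adjacent to $y$. (The second condition is vacuous if $\alpha$ is a leaf.) For $\alpha\in\cA$ and $w\in V_\alpha$, let $S(w)$ be the set of neighbours $y\in B$ of $w$ for which $\alpha$ is safe.

\begin{claim}\label{clique}
If $y\in S(w)$, then $w$ is not mobile and $|S(w)|\le b-x(y)$.
\end{claim}
\begin{proof}
Let $w\in V_\alpha$. We first show that every colour of $\cA$ is accessible in $f_{y,w}$. A colour that is neither $\alpha$ nor a descendant of $\alpha$ has a path to a light colour avoiding $\alpha$, and this path is still present.

Next consider $\alpha$, which we may assume is full. In $f$, some vertex of $V_\alpha$ can move to the second colour on a path from $\alpha$ to a light colour. By Claim~\ref{solo} this vertex is not $w$, so the path is still present.

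Finally, since $\alpha$ is safe for $y$, each gate of $\alpha$ has an exit with no neighbour in $(V_\alpha\setminus\{w\})\cup\{y\}$. So each gate still has an arc to $\alpha$. By (G1), all the descendants of $\alpha$ are accessible.

By the choice of $f$, the set of accessible colours of $f_{y,w}$ is therefore exactly $\cA$. Applying Claim~\ref{stuck} to $f_{y,w}$ shows that $w$ is not mobile.

Now let $y'\in S(w)\setminus\{y\}$. Its colour in $f_{y,w}$ lies in $\cB$ and so is not accessible. Hence $y'$ cannot move to $\alpha$ in $f_{y,w}$. But $\alpha\in L(y')$ and $y'$ has no neighbour in $V_\alpha\setminus\{w\}$, so $y'$ is adjacent to $y$. Thus $|S(w)|\le d(y,B)+1\le b-x(y)$ by~\eqref{degB}.
\end{proof}

The rest of the proof depends on whether or not $t\ge b$.

\subsection{Case 1: $t\ge b$}
Let $W$ be the set of vertices in leaf classes that are not mobile, and let $j$ be the number of light colours in $\cN$. By~\eqref{sizes} and~\eqref{nonleaf}, the leaf classes contain at most
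\[
(ra-1)-(r|\cN|-j)=rt-1+j
\]
vertices. The $j$ light colours in $\cN$ are roots of distinct trees. Each of these trees has a leaf in $\cP$, whose class contains a mobile vertex. Hence $|W|\le rt-1$.

The list of each $y\in B$ contains at least $a-|\cN|=t$ leaves. A leaf $\alpha\in L(y)$ is safe for $y$ unless $x_\alpha(y)\ge1$. So $y\in S(w)$ for at least $t-x(y)$ vertices $w$ in leaf classes, and these lie in $W$ by Claim~\ref{clique}. Using Claim~\ref{clique} again,
\[
|W|\ \ge\ \sum_{w\in W}\ \sum_{y\in S(w)}\frac1{b-x(y)}\ \ge\ \sum_{y\in B}\frac{t-x(y)}{b-x(y)}\ \ge\ (rb+1)\frac tb\ >\ rt .
\]
The third inequality holds because $0\le x(y)<b\le t$. This is a contradiction.

\subsection{Case 2: $t\le b-1$}
By~\eqref{branch} and $h\ge 1$,
\begin{equation}\label{narrow}
h\le b-1\qquad\text{and}\qquad \operatorname{ch}(\alpha)\le b-1\ \text{ for all }\alpha\in\cN .
\end{equation}
We will obtain incompatible lower and upper bounds on $X$.

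Starting at the roots and working towards the leaves, declare each accessible colour to be \emph{kept} or \emph{discarded}. A colour is discarded if it is a gate, it has at most two exits, and its parent is kept. All other accessible colours, including the roots, are kept. Let $q$ be the number of discarded colours, and let $M$ be the number of mobile vertices in kept classes.

\begin{claim}\label{lower}
$X\ge bM+a+b-q$.
\end{claim}
\begin{proof}
Fix $y\in B$. We show that at least $a-q-x(y)$ kept colours are safe for $y$. There are at least $a-q$ kept colours in $L(y)$. Let $\alpha$ be one of them that is not safe for $y$. If $d(y,V_\alpha)\ge2$, charge $\alpha$ to itself. Otherwise $\alpha$ has a gate all of whose exits are adjacent to $y$, and we charge $\alpha$ to one such gate. It suffices to show that each $\gamma\in\cA$ receives at most $x_\gamma(y)$ charges.

A colour $\gamma$ can be charged only by itself and by its parent. If it is charged by itself then $x_\gamma(y)\ge1$. If it is charged by its parent then $y$ is adjacent to an exit of $\gamma$. This exit is not a solo neighbour of $y$, by Claim~\ref{solo}. So either $\gamma\notin L(y)$ or $d(y,V_\gamma)\ge2$, and again $x_\gamma(y)\ge1$. If $\gamma$ is charged twice then it is a kept gate of a kept colour, so it has at least three exits. All of them are adjacent to $y$, and thus $x_\gamma(y)\ge2$, as required.

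The discarded colours are full, so by~\eqref{sizes} the kept classes contain at most $r(a-q)-1-M$ vertices that are not mobile. Sum $|S(w)|$ over all $w$ in kept classes. By Claim~\ref{clique},
\[
(a-q)(rb+1)-X\le b\bigl(r(a-q)-1-M\bigr),
\]
which rearranges to the claim.
\end{proof}

Let $\cZ$ be the set of colours that receive an arc from a discarded sibling, and put $z:=|\cZ|$. By (G2), each colour in $\cZ$ is kept, has at most two exits, and receives an arc from only one discarded sibling.

\begin{claim}\label{upper}
$X\le bM+4q+2z-a-b-p$.
\end{claim}
\begin{proof}
We will show that $A$ spans many edges, so that few edges are left to go to $B$. To do so we specify from which side the edges between two classes are counted.

For distinct $\alpha,\beta\in\cP$, define weights in $\{0,1,2\}$ with $\omega(\alpha,\beta)+\omega(\beta,\alpha)=2$ as follows.
\begin{itemize}
\item[(W1)] If one colour, say $\beta$, is the parent of the other, put $\omega(\alpha,\beta):=2$.
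\item[(W2)] Suppose that $\alpha$ and $\beta$ are siblings joined by arcs in both directions. By (G2), at most one of them is discarded. If both are kept, put $\omega(\alpha,\beta):=1$. If, say, $\beta$ is discarded, put $\omega(\alpha,\beta):=2$.
\item[(W3)] For every other pair, Fact~\ref{forest}(ii) shows that at least one of the two arcs is absent. Name the colours so that $\alpha\to\beta$ is absent, and put $\omega(\alpha,\beta):=2$.
\end{itemize}
For $\alpha\in\cP$, also put $\omega(\alpha,\beta):=2$ if $\beta\in\cR$, and $\omega(\alpha,\beta):=0$ if $\beta=\alpha$ or $\beta\in\cB\cup\cC$. Then
\begin{equation}\label{identity}
2e(G[A])=\sum_{v\in R}d(v,R)+\sum_{\alpha\in\cP}\ \sum_{v\in V_\alpha}\ \sum_{\beta\in\Gamma}\omega(\alpha,\beta)\,d(v,V_\beta).
\end{equation}

We define a \emph{loss} $\lambda(v)$ for each $v\in A$. If $v\in R$, let $\lambda(v):=h-1$ if $v$ is mobile, and $\lambda(v):=0$ otherwise. If $v\in V_\alpha$ with $\alpha\in\cP$, let $\lambda(v)$ be the sum of $\omega(\alpha,\beta)$ over all colours $\beta$ to which $v$ can move. In both cases, only mobile vertices have positive loss. Put $\Lambda:=\sum_{v\in A}\lambda(v)$.

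Every list contains at least $k-b-c-p=h$ roots. So each $v\in R$ satisfies $d(v,R)\ge h-1-\lambda(v)$.

Now let $v\in V_\alpha$ with $\alpha\in\cP$. For each $\beta\in L(v)\setminus\{\alpha\}$, either $v$ can move to $\beta$ or $d(v,V_\beta)\ge1$. Hence
\begin{align*}
\lambda(v)+\sum_{\beta\in\Gamma}\omega(\alpha,\beta)\,d(v,V_\beta)
&\ge\sum_{\beta\in L(v)}\omega(\alpha,\beta)\ \ge\ 2k-\sum_{\beta\in\Gamma}\bigl(2-\omega(\alpha,\beta)\bigr)\\
&=2(a-1)-\sum_{\beta\in\cP\setminus\{\alpha\}}\omega(\beta,\alpha).
\end{align*}
Each class in $\cP$ has $r$ vertices, and the weights on the ordered pairs of distinct colours in $\cP$ sum to $p(p-1)$. So~\eqref{identity} gives
\[
2e(G[A])\ge (h-1)|R|+rp(2a-p-1)-\Lambda .
\]
Note that $k-h=b+c+p$ and $k-2a+p=b+c-h$. Using $\Delta(G)\le k-1$, together with~\eqref{cross} and~\eqref{sizesR}, we obtain
\begin{align*}
e(A,B)&\le (k-1)(|R|+rp)-2e(G[A])-e(A,C)\\
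&\le (k-h)|R|+rp(k-2a+p)-rac+\Lambda\\
&\le (b+c+p)(rh-1)+rp(b+c-h)-rac+\Lambda\\
&=rab-(b+c+p)+\Lambda .
\end{align*}
Comparing this with~\eqref{cross} yields $X\le\Lambda-a-b-p$. It remains to prove that
\begin{equation}\label{loss}
\Lambda\le bM+4q+2z .
\end{equation}

By~\eqref{narrow}, each mobile vertex of $R$ has loss at most $b$. Consider $v\in V_\alpha$ with $\alpha\in\cP$, and a colour $\beta$ that contributes a positive amount to $\lambda(v)$. Then $\beta\in\cA$ and $\alpha\to\beta$ is an arc. If $\beta$ is a root then it is the parent of $\alpha$, by Fact~\ref{forest}(i). If $\beta\in\cP$ then, by (W1)--(W3), it is either the parent of $\alpha$ or a sibling joined to $\alpha$ in both directions. The parent contributes $2$ if $v$ is an exit, and nothing otherwise.

Suppose that $\alpha$ is discarded. Then its siblings contribute nothing, by (W2). Since $\alpha$ has at most two exits, the total loss of $V_\alpha$ is at most $4$.

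Suppose that $\alpha$ is kept. By~\eqref{narrow} it has at most $b-2$ siblings. Each of them contributes at most $1$, except that one discarded sibling may contribute $2$ when $\alpha\in\cZ$. So $\lambda(v)\le b$ unless $\alpha\in\cZ$ and $v$ is an exit, in which case $\lambda(v)\le b+1$. There are at most $2z$ such exceptional vertices. This proves~\eqref{loss}, and with it the claim.
\end{proof}

Claims~\ref{lower} and~\ref{upper}, together with $a=h+p$, give
\begin{equation}\label{combined}
5q+2z\ge 2h+2b+3p .
\end{equation}
Let $q_0$ be the number of discarded leaves, and choose one child of each of the other $q-q_0$ discarded colours. These children are distinct and kept. They do not lie in $\cZ$, because a colour with a discarded sibling has a kept parent. Hence $p\ge q+z+(q-q_0)$. Substituting this into~\eqref{combined} gives $2q\ge 2h+2b+3(q-q_0)$, and so
\begin{equation}\label{manyleaves}
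q_0\ge h+b .
\end{equation}

On the other hand, $q_0$ is at most the number of leaves in $\cP$, which equals
\[
p-|\cN\cap\cP|=t-h+|\cN\cap\cR| .
\]
By~\eqref{sizesR} and~\eqref{nonleaf}, and since $r\ge 2$, we have $(r-1)|\cN\cap\cR|<rh\le 2(r-1)h$. Thus $|\cN\cap\cR|\le 2h-1$, and
\[
q_0\le (b-1)-h+(2h-1)=h+b-2 .
\]
This contradicts~\eqref{manyleaves} and completes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{alg}}\label{secalg}
We add the vertices one at a time and maintain a strongly equitable colouring of the graph built so far. The first $k$ vertices receive distinct colours. When a later vertex is added, the current colouring is a near-colouring $f$ of the enlarged graph.

Given $f$, compute the set $B$, one near-colouring $f_y$ for each $y\in B$, and $f_{y,w}$ for each solo neighbour $w$ of $y$. Then carry out the first of the following steps that applies.
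\begin{itemize}
\item[(1)] If, in $f$ or in some $f_{y,w}$, the uncoloured vertex can move to an accessible colour, then complete the colouring as in Claim~\ref{stuck}. (We test $f$ before computing $B$.)
\item[(2)] If a full colour has a path to a colour used at most $r-2$ times, then shift along this path.
\item[(3)] If some $f_{y,w}$ has more accessible colours than $f$, then replace $f$ by $f_{y,w}$.
\end{itemize}

One of these steps always applies. Indeed, once a near-colouring is available, Section~\ref{secproof} uses the choice of $G$ and $f$ in only three places: in Claim~\ref{stuck}, which is applied to $f$ and to the $f_{y,w}$; in Claim~\ref{almostfull}; and in Claim~\ref{clique}. These uses amount to the failure of (1), (2) and (3) respectively.

Step (2) reduces the number of full colours. Step (3) preserves that number and reduces the number of inaccessible colours. Both numbers lie between $0$ and $k-1$, so we reach step (1) within $k^2$ rounds. There are at most $k|G|$ colours, and each round consists of polynomially many reachability computations. So the total running time is polynomial in $|G|$ and $k$.\qed

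\section{Possible extensions of Theorem~\ref{main}}
Our counts rely on a bound on the maximum degree. They do not settle the degree sequence conjecture of Balogh, Kostochka and Treglown~\cite{bkt}, nor the list version of the Chen--Lih--Wu conjecture, which was also proposed in~\cite{kpw}. We close with two questions in which some degrees may exceed $k-1$. The first asks for a common generalisation of Conjecture~\ref{kpw} and the Ore-type theorem of~\cite{ore}.

\begin{ques}
Suppose that $d(v)+d(w)\le 2k-1$ for every edge $vw$ of $G$. Is $G$ equitably $k$-choosable?
\end{ques}

In the second, vertices of high degree are compensated with longer lists.

\begin{ques}
Suppose that $|L(v)|\ge\max\{k,d(v)+1\}$ for every vertex $v$ of $G$. Does $G$ have an $L$-colouring in which every class has size at most $\lceil |G|/k\rceil$?
\end{ques}

\end{document}
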